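\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{conj}[thm]{Conjecture}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{ex}[thm]{Example}
\theoremstyle{remark}
\newtheorem*{rmk}{Remark}

\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fs}{\mathfrak{s}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\mm}{\mathcal{M}}
\newcommand{\ee}{\mathbb{E}}
\newcommand{\SW}{\mathrm{SWAP}}
\newcommand{\CZ}{\mathrm{CZ}}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\tr}{tr}

\title{Identifiability of Random Quantum Circuits using Jacobian Matroids}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The complexity of a unitary is the least number of two-qubit gates that implement it exactly. Random circuits are expected to admit no shortcuts for an exponentially long time, but earlier lower bounds lose a polynomial factor. We remove this loss. A brickwork circuit of $R$ Haar-random gates on a ring of $n$ qubits almost surely has complexity exactly $R$ whenever $R\le 4^n/9-O(n^8)$. Up to trivial moves, it is even the only circuit of size at most $R$, on any architecture, that implements its unitary. The range is best possible up to the additive polynomial. We also show that the parameter-counting bound for CNOT circuits is attained on an open set of unitaries, again up to an additive polynomial.
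\end{abstract}

\section{Introduction}

A quantum circuit is optimal if no smaller circuit implements the same unitary. It is identifiable if the unitary determines it among all circuits of at most its size. Brown and Susskind \cite{BS} conjectured that the complexity of a random circuit on $n$ qubits grows linearly with its size for a time exponential in $n$. Behind the conjecture is the expectation that different circuits almost never collide, so that a random circuit remains optimal until it runs out of room in the unitary group.

Linear growth of exact complexity was established by Haferkamp, Faist, Kothakonda, Eisert and Yunger Halpern \cite{HFKEY}, who bounded the rank of a Jacobian at Clifford circuits. For a brickwork of $R$ gates their lower bound has order $R/n^2$. Li \cite{Li} gave shorter proofs. These arguments gain one dimension per block of gates, and so lose a factor of order at least $n$. Unitary designs give lower bounds on approximate complexity \cite{BHH,CHH}, also with polynomial losses. In \cite{FGZ}, random brickwork circuits of logarithmic depth are learned gate by gate, and in \cite{WKK} full rank of the Jacobian at the parameter count is checked numerically for at most five qubits. To our knowledge, neither optimality nor identifiability was known for deep random circuits.

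Our goal is to prove both properties for all sizes up to $4^n/9-O(n^8)$. The approach comes from phylogenetics, where Hollering and Sullivant \cite{HS} identify a discrete parameter by comparing matroids of Jacobians, and certify the required ranks by specializing the parameters. For us the discrete parameter is the architecture of the circuit, and the ground set of the matroid is the set of Pauli strings. Section \ref{sec:prelim} gives the background. Section \ref{sec:cert} contains the identifiability criterion, together with a lemma that lets a certificate of polynomial size control a circuit of exponential size. In Section \ref{sec:brick} we construct the certificates and prove the main result, Theorem \ref{thm:main}. We end in Section \ref{sec:cnot} with circuits of CNOT gates. All results concern exact implementation without ancillas.

\section{Preliminaries}\label{sec:prelim}

In this section we define identifiability for circuits and describe the matroid that we use to study it. Throughout, $n\ge4$ is even, $d=2^n$ and $N=4^n-1$. Unitaries are taken up to phase, and all implied constants are absolute.

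\subsection{Identifiability of Quantum Circuits}

A \emph{free gate} is a product of single-qubit unitaries and a permutation of the qubits. A \emph{circuit of size $R$} is a word in free gates and $R$ two-qubit gates, which may act on any pairs. The \emph{complexity} of a unitary is the least size of a circuit having it as product.

\begin{defn}
Two circuits are \emph{equivalent} if they are connected by the following moves and their inverses.
\begin{enumerate}
\item Exchange consecutive two-qubit gates on disjoint pairs.
\item Multiply consecutive free gates, or delete a trivial free gate.
\item Replace $gf$ by $f\,(f^{-1}gf)$, where $f$ is free.
\item Absorb into a two-qubit gate a neighboring free gate on the same pair.
\end{enumerate}
A circuit is \emph{identifiable} if it is equivalent to every circuit of at most its size that has the same product.
\end{defn}

The moves preserve size, so identifiable circuits are optimal. Every circuit is equivalent to one of the form $\pi u\,g_R\cdots g_1$, where $\pi$ is a permutation and $u\in SU(2)^n$. The permutation and the list of pairs on which the $g_j$ act form the \emph{architecture} $A$. The product defines a map
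\[
\psi_A:SU(4)^R\times SU(2)^n\to PU(d),
\]
which is polynomial if we view $PU(d)$ in its adjoint representation. Let $V_A$ be the Zariski closure of its image, an irreducible real variety. A property is \emph{generic} if it holds outside a proper algebraic subset of the parameters. It then holds almost surely for Haar-random gates.

In the \emph{brickwork}, the qubits are indexed by $\mathbb Z_n$, and layer $t$ has a gate on $\{x,x+1\}$ for each $x\equiv t \pmod 2$. We write $B_\tau$ for the architecture formed by layers $1,\dots,\tau$. It has size $R=n\tau/2$.

\subsection{Jacobian Matroids}

Let $\fp$ be the real space of traceless Hermitian matrices, with inner product $\tr(PP')/d$. The $N$ nontrivial Pauli strings form an orthonormal basis, and we ignore their signs. Let $\fp_Q$ be the subspace supported on a set $Q$ of qubits.

The two-qubit gates divide each qubit into \emph{wires}. We use the Heisenberg picture: an operator $O$ placed after $G=g_j\cdots g_1$ is identified with $G^{-1}OG$ at the input. The operators on a wire $w$ then form a $3$-dimensional space $\fs_w\subset\fp$, and those on the two qubits of a gate $b$ form a $15$-dimensional space $\fg_b$. If $b$ has inputs $w_1,w_2$ and outputs $w_3,w_4$, we put $\fn_b=\fs_{w_1}\otimes\fs_{w_2}$, so that
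\begin{equation}\label{eq:gate}
\fg_b=\fs_{w_1}\oplus\fs_{w_2}\oplus\fn_b=\fs_{w_3}\oplus\fs_{w_4}\oplus(\fs_{w_3}\otimes\fs_{w_4}).
\end{equation}
Differentiating $U=\psi_A(g,u)$ and using \eqref{eq:gate}, we find that the image of $iU^{-1}dU$ is
\begin{equation}\label{eq:tangent}
T_A(g)=\sum_w\fs_w+\sum_b\fg_b=\sum_{w\text{ initial}}\fs_w+\sum_b\fn_b .
\end{equation}
Hence $\dim V_A$, which is the generic value of $\dim T_A(g)$, is at most $3n+9R$.

\begin{defn}
Take bases of the summands on the right of \eqref{eq:tangent} as the rows of a matrix whose columns are indexed by the Pauli strings. The column matroid of this matrix at generic $g$ is the \emph{Jacobian matroid} $\mm(A)$.
\end{defn}

This is the construction used in \cite{HS}, with an invariant frame in place of coordinates. If $S$ is a set of Pauli strings with span $E$, then for generic $g$,
\begin{equation}\label{eq:corank}
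\dim(E\cap T_A(g))=\rank\mm(A)-\rank_{\mm(A)}(S^c).
\end{equation}
Specializing the gates can only lower a rank. A single choice of gates therefore certifies a lower bound on the generic dimension of any sum of the spaces above.

\begin{ex}
If all gates are Clifford gates, then each summand of \eqref{eq:tangent} is spanned by Pauli strings. The rank is then the number of distinct strings that occur. This is the specialization used in \cite{HFKEY}.
\end{ex}

\section{Certifying Identifiability With Jacobian Matroids}\label{sec:cert}

Our starting point is a version of \cite[Proposition 3.1]{HS} that keeps the tangent space itself, as is common in the study of tensor decompositions \cite{CO}.

\begin{prop}\label{prop:crit}
Let $A$ have size $R$, and suppose that $\dim V_A=3n+9R$. For almost every $g$ the following holds. If a circuit with architecture $A'$, size $R'\le R$ and gates $g'$ has product $\psi_A(g,u)$ for some $u$, then $R'=R$ and $T_{A'}(g')\subseteq T_A(g)$.
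\end{prop}

\begin{proof}
The assertion is unchanged if we multiply both circuits by a final free gate, so it suffices to prove it for generic $(g,u)$. There are finitely many $A'$. If $V_A\not\subseteq V_{A'}$, then $\psi_A(g,u)\notin V_{A'}$ generically. Otherwise
\[
3n+9R=\dim V_A\le\dim V_{A'}\le 3n+9R',
\]
so $R'=R$, and $V_A=V_{A'}$ by irreducibility. Generically $\psi_A(g,u)$ is a nonsingular point of this variety, and the image of $d\psi_A$ is the tangent space there. That space contains the image of $d\psi_{A'}$ at every preimage of the point.
\end{proof}

Thus we need the rank of $\mm(A)$, and the coranks \eqref{eq:corank} of certain small sets. The difficulty is that $A$ may be exponentially large. We will attach a polynomial-size certificate to an arbitrary circuit by means of the following result, which is the case of fourth moments in \cite[Theorem 5]{BHH}.

\begin{thm}[Brand\~ao--Harrow--Horodecki]\label{thm:bhh}
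Let $\nu$ be the distribution that applies independent Haar-random gates either to the pairs $(1,2),\dots,(n-1,n)$ or to the pairs $(2,3),\dots,(n-2,n-1)$, each with probability $1/2$. There is an absolute constant $\gamma<1$ such that, for all $k$, the averages of $g^{\otimes4}\otimes\bar g^{\otimes4}$ under $\nu^{*k}$ and under Haar measure on $U(d)$ differ by at most $\gamma^k$ in operator norm.
\end{thm}

\begin{lemma}\label{lem:trans}
There is an even number $D=O(n)$ with the following property. Let $W\subset\fp$ be spanned by $m\ge1$ Pauli strings, and let $T\subset\fp$ be any subspace of codimension $K\ge32m^2$. Then $gWg^{-1}\cap T=0$ for some product $g$ of $D$ brickwork layers.
\end{lemma}

\begin{proof}
Let $\Pi$ be the orthogonal projection onto $T^\perp$, and put $\sigma=K/N$. Let $v_1,\dots,v_m$ be the conjugates by $g$ of the strings spanning $W$, and put $\Gamma_{ij}(g)=\langle v_i,\Pi v_j\rangle$. It suffices to make $\Gamma$ invertible. This holds as soon as
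\[
F(g)=\sum_{i,j}\langle v_i,(\Pi-\sigma I)v_j\rangle^2=\sum_{i,j}(\Gamma_{ij}-\sigma\delta_{ij})^2<\sigma^2 .
\]

First let $g$ be Haar distributed in $SU(d)$. The adjoint representation is irreducible, so $\ee\,\Gamma_{ij}=\sigma\delta_{ij}$. Give $SU(d)$ the Hilbert--Schmidt metric. Since $v_i$ is unitary, its derivative $[X,v_i]$ in a unit direction $X$ has norm at most $2/\sqrt d$ in $\fp$. Hence
\[
|\nabla\Gamma_{ij}|^2\le\frac4d\bigl(\|\Pi v_i\|+\|\Pi v_j\|\bigr)^2\le\frac8d(\Gamma_{ii}+\Gamma_{jj}).
\]
The least positive eigenvalue of the Laplacian is the Casimir eigenvalue $N/d$ of the defining representation. The Poincar\'e inequality therefore gives $\operatorname{Var}\Gamma_{ij}\le16\sigma/N$, and so
\[
\ee F\le16m^2\sigma^2/K\le\sigma^2/2 .
\]

The function $F$ is a form of bidegree $(4,4)$ in the entries of $g$ and $\bar g$. As $m\le d$, its coefficients have total absolute value $d^{O(1)}$, while $\sigma^2\ge d^{-4}$. By Theorem \ref{thm:bhh}, for some $k=O(n)$ that does not depend on $W$ or $T$, the average of $F$ under $\nu^{*k}$ is less than $\sigma^2$. After padding with identity gates, every element of the support of $\nu^{*k}$ is a product of $D=2k$ brickwork layers.
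\end{proof}

\section{Identifiability of Brickwork Circuits}\label{sec:brick}

In this section we construct Clifford certificates and use them to compute the ranks required by Proposition \ref{prop:crit}. We begin with some geometry.

\subsection{Preliminaries on Brickwork Circuits}

A wire between layers $t$ and $t+1$ has \emph{height} $t$. It is \emph{rightward} if it is the left input of its next gate, and \emph{leftward} otherwise. The right output of a gate is rightward and the left output is leftward. Joining the rightward wires at each gate, and likewise the leftward wires, we obtain \emph{lines} that move one site per layer. Each gate is the crossing of a rightward line and a leftward line.

A \emph{cut} is a choice of one wire on each qubit that separates a downward closed set of gates from the remaining gates. Neighboring wires of a cut differ in height by at most one, so all its heights lie within $n/2$ of each other. Reading a cut from left to right, a rightward wire followed by a leftward wire are the inputs of a gate. A leftward wire followed by a rightward wire are the outputs of a gate. Moving the cut through a gate interchanges these two patterns. We write $T[c,\tau]$ for the space \eqref{eq:tangent} of the circuit formed by the gates above the cut $c$ in layers at most $\tau$.

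\begin{defn}
The \emph{cells} of a cut are its pairs of wires that are the inputs of one gate, together with its remaining single wires. For distinct cells $Q_1,Q_2$ we put $E(Q_1,Q_2)=\fp_{Q_1}\otimes\fp_{Q_2}$, regarded as a space of operators on the cut.
\end{defn}

Suppose that $Q_1$ lies immediately to the left of $Q_2$. We put $\epsilon^+=1$ if $Q_1$ contains a rightward wire and $Q_2$ a leftward wire. Once we pass through the gates of the cells, these two lines are the inputs of a gate $b^+$, and $\fn_{b^+}\subseteq E(Q_1,Q_2)$. In this case at least one of the cells is a pair. We put $\epsilon^-=1$ if $Q_1$ contains a leftward wire and $Q_2$ a rightward wire. These two wires are then the outputs of a gate $b^-$. In all other cases, including that of nonadjacent cells, the corresponding $\epsilon^{\pm}$ is $0$. Finally, let
\[
\kappa=\begin{cases}9\epsilon^++9\epsilon^-&\text{if the cells are adjacent,}\\ 6&\text{otherwise.}\end{cases}
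\]

\subsection{Brickwork Circuits at Clifford Points}

An \emph{exchange gate} is $\SW\cdot\CZ$ multiplied on both sides by single-qubit Clifford gates. Conjugation by $\CZ$ takes $X\otimes I$, $Y\otimes I$, $Z\otimes I$ to $X\otimes Z$, $Y\otimes Z$, $Z\otimes I$. Exchange gates therefore have the following property, which also holds with inputs and outputs interchanged.
\begin{itemize}
\item[(E)] A Pauli string that is nontrivial on exactly one input is nontrivial on the output on the same line. It is trivial on the other output for exactly one of the three choices on that input.
\end{itemize}
The first assertion expresses dual unitarity \cite{BKP}, and the next lemma is its familiar consequence for light cones. Throughout this subsection $n$ is sufficiently large.

\begin{lemma}\label{lem:cone}
Suppose all gates are exchange gates. Let $b$ be a gate above a cut $c$, with no wire of $c$ more than $3\sqrt n$ layers below $b$. Let $P\in\fn_b$ be a Pauli string. On $c$, the string $P$ is supported on the arc of length $O(\sqrt n)$ that runs from the rightward line of $b$ to its leftward line, and $P$ is nontrivial at both ends of this arc.

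The time-reversed statement holds for a gate below $c$ and a string that is nontrivial on both of its outputs. The arc then runs from the leftward line to the rightward line.
\end{lemma}

\begin{proof}
Raise $c$ through all gates that precede $b$. The claim holds on the resulting cut, which contains the inputs of $b$. Now lower the cut one gate at a time. A gate that involves neither end of the arc lies inside it or outside it, and preserves the claim. At a gate that involves an end, the other output lies outside the arc, so $P$ is trivial there. By (E), $P$ is nontrivial at the new end. The second statement is symmetric.
\end{proof}

A \emph{random} exchange gate is obtained by choosing its four single-qubit Clifford factors independently and uniformly. The proof of the next lemma uses the domain-wall calculation of \cite{NVH}.

\begin{lemma}\label{lem:mix}
Let $P,P'$ be Pauli strings, not both trivial. The probability that $t$ layers of independent random exchange gates take $P$ to $P'$ is at most $N^{-1}+0.9^{\lfloor t/2\rfloor}$.
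\end{lemma}

\begin{proof}
We work with real functions on $\{I,X,Y,Z\}^n$. On one qubit, let $\alpha$ be the indicator of $I$ and let $\beta$ be the constant function $1/2$. These are unit vectors with $\langle\alpha,\beta\rangle=1/2$.

The transition matrix of one gate is symmetric, and its range consists of functions that depend only on the support of the string. It fixes the empty support. On the supports $10,01,11$ it acts by
\[
\begin{pmatrix}0&1/3&2/3\\1/3&0&2/3\\2/9&2/9&5/9\end{pmatrix},
\]
which has eigenvalues $1,-1/3,-1/9$. Thus the transition matrix fixes the span of $\alpha\alpha$ and $\beta\beta$, and has norm $1/3$ on its orthogonal complement. The orthogonal projection onto this span sends both $\alpha\beta$ and $\beta\alpha$ to $\frac25(\alpha\alpha+\beta\beta)$.

Let $M_1,M_2$ be the transition matrices of two consecutive layers, and let $\Pi_1,\Pi_2$ be the projections onto their fixed spaces. The range of $\Pi_i$ has a basis of the words in $\alpha,\beta$ that are constant on the pairs of layer $i$. A nonconstant word of this kind changes letter inside some pair of the other layer. The other projection therefore takes it to a nonnegative combination of basis words of total weight at most $4/5$. Modulo the two constant words, $\Pi_1\Pi_2\Pi_1$ thus has spectral radius at most $(4/5)^2$. Since it is self-adjoint, $\|\Pi_2\Pi_1\|\le4/5$ on the orthogonal complement $H$ of the constant words.

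Let $f\in H$ be a unit vector, and put $p=\|\Pi_1f\|$. Then
\[
\|\Pi_2M_1f\|\le\tfrac45p+\tfrac13\sqrt{1-p^2}\le\tfrac{13}{15},
\qquad
\|M_2M_1f\|^2\le\tfrac19+\tfrac89\bigl(\tfrac{13}{15}\bigr)^2<0.9^2 .
\]
If $P$ is nontrivial, its indicator is the uniform distribution on the nontrivial strings plus a vector in $H$ of norm at most one, and the bound follows. If $P$ is trivial, the probability is zero.
\end{proof}

We can now construct the certificate. A \emph{gate string} is one of the nine Pauli strings in some $\fn_b$.

\begin{lemma}\label{lem:cert}
Consider $L\le n^5$ brickwork layers. Let $c_1,\dots,c_J$, where $J\ge0$, be cuts within these layers, each a translate of the previous one by $2n$ layers. Fix two cells of $c_1$, and let $E_j$ be the space $E(Q_1,Q_2)$ of their translates on $c_j$. There is a choice of exchange gates such that
\begin{enumerate}
\item the $9nL/2$ gate strings are distinct;
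\item no Pauli string lies in two of the $E_j$;
\item at most $\kappa$ of the Pauli strings in each $E_j$ are gate strings.
\end{enumerate}
\end{lemma}

\begin{proof}
Choose the gates at random, and put $\ell=\lceil\sqrt n\rceil$. Each string in $E_j$ is a product of two nontrivial factors, one on each cell. Each gate string is a single factor on the inputs of a gate. Every factor has a height, and a coincidence in (1)--(3) says that a product of two, three or four factors is trivial.

Suppose that a band of $\ell$ layers separates the factors into two groups, one of which has nontrivial product. Transport the two products to the edges of the band. The resulting strings are independent of the gates in the band, so by Lemma \ref{lem:mix} the coincidence has probability $e^{-\Omega(\sqrt n)}$. There are only polynomially many possible coincidences, so we may fix gates for which none of this kind occurs. This gives (2). In any remaining coincidence in (1) or (3), all the heights lie within $2\sqrt n$ of each other.

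For (1), suppose that gates $a$ and $b$ share a gate string and that $a$ is not in a later layer than $b$. Apply Lemma \ref{lem:cone} to $b$ and the flat cut through the inputs of $a$. The arc must consist of these two inputs, so $a=b$.

For (3), truncate the heights of $c_j$ to the interval between the heights of the two cells. This gives a cut $c$ that still contains both cells. Let $P\in E_j$ be a gate string of $b$. If $b$ is above $c$, then Lemma \ref{lem:cone} applies. If $b$ is below $c$, follow $P$ upward for as long as it occupies a single wire. It occupies at least two wires of $c$, so it becomes nontrivial on both outputs of some gate $b'$ below $c$. The time-reversed lemma applies to $b'$.

In either case the two cells meet a short arc. Name them so that $Q_1$ is to the left of $Q_2$, and call the wires between them the \emph{gap}. The arc begins in $Q_1$ and ends in $Q_2$. Each cell has at most one wire of each direction, so there is at most one possible gate $b$ above $c$ and at most one possible gate $b'$ below $c$. If the gap is empty, these are $b^+$ and $b^-$, and each accounts for at most nine strings.

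If the gap is not empty, we claim that each accounts for at most three. Consider $b$, and raise $c$ through the gates of the two cells. The arc now consists of the gap and two end wires. Since $P$ is trivial on the gap, it is a product of single-qubit Pauli operators on the end wires. Suppose that the gap contains a leftward wire. Raise the cut through gates inside the gap until the gap begins with a leftward wire. This wire and the left end of the arc are the inputs of a gate other than $b$. By Lemma \ref{lem:cone}, $P$ is trivial on the left output of that gate. By (E), this determines the factor of $P$ at the left end, which leaves three choices for $P$. If the gap has only rightward wires, we argue in the same way at the right end. For $b'$ the arc already consists of the gap and two end wires, and the time-reversed argument applies.
\end{proof}

\subsection{Dimension of Brickwork Varieties}

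Let $\rho(\tau)=\dim V_{B_\tau}$ be the rank of $\mm(B_\tau)$. By submodularity, a loss of rank in one layer recurs in every further layer. Diminishing increments play a similar role for secant varieties \cite{BC}. We will show that the accumulated loss is too large to be compatible with the certificate.

\begin{thm}\label{thm:dim}
There is a constant $C_0$ such that, with $R=n\tau/2$,
\[
\rho(\tau)=\begin{cases}3n+9R&\text{if }R\le 4^n/9-C_0n^6,\\ 4^n-1&\text{if }R\ge 4^n/9+C_0n^7.\end{cases}
\]
\end{thm}

\begin{proof}
The increment $\Delta(\tau)=\rho(\tau+1)-\rho(\tau)$ is at most $9n/2$. It is the generic dimension of the span of one layer modulo the span of the $\tau$ layers that follow it. The latter span grows with $\tau$, so $\Delta$ is nonincreasing. Nearest-neighbor gates generate $PU(d)$, so $\rho$ eventually equals $N$. It follows that $\Delta(\tau)\ge1$ whenever $\rho(\tau)<N$. By enlarging $C_0$ we may assume that $n$ is large.

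Take $D$ from Lemma \ref{lem:trans}, and put $L=9nD/2$, $m=9nL/2$ and $K=32m^2=O(n^6)$. Suppose that $\rho(\tau)\le N-K$. Consider a brickwork consisting of $L$ layers, then $D$ layers, then $\tau$ layers. Choose the first part by Lemma \ref{lem:cert}, so that its gate strings span a space $W$ of dimension $m$. Choose the last part generically, so that it spans a space $T$ of dimension $\rho(\tau)$. Lemma \ref{lem:trans} supplies the middle part, which makes the sum of $W$ and $T$ direct. Hence
\[
\rho(L+D+\tau)\ge\rho(\tau)+m .
\]
If $\Delta(\tau)\le9n/2-1$, then monotonicity of $\Delta$ gives
\[
\rho(L+D+\tau)\le\rho(\tau)+(9n/2-1)(L+D)=\rho(\tau)+m-D,
\]
a contradiction. So $\Delta(\tau)=9n/2$ whenever $\rho(\tau)\le N-K$. Since $\rho(0)=3n$, the first case follows. Once $\rho$ exceeds $N-K$, it reaches $N$ within $K$ further layers, which gives the second case.
\end{proof}

Lowering a cut through a gate adds at most nine dimensions, by \eqref{eq:gate}. Therefore, in the first case of the theorem, the sum on the right of \eqref{eq:tangent} for $T[c,\tau]$ is generically direct for every cut $c$ with heights in $[0,\tau]$.

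\subsection{Identifiability of the Architecture and the Gates}

We next compute the coranks \eqref{eq:corank}. They show that a nine-dimensional space of tangent directions can join two cells only if a gate does.

\begin{prop}\label{prop:cells}
There is a constant $C$ with the following property. Suppose that $n\tau/2\le4^n/9-Cn^8$. Let $c$ be a cut with heights in $[0,\tau]$, let $Q_1,Q_2$ be distinct cells of $c$, and put $E=E(Q_1,Q_2)$. For generic gates, if $\epsilon^+=1$ then $E\cap T[c,\tau+2]=\fn_{b^+}$, and otherwise $\dim(E\cap T[c,\tau+2])\le6$.
\end{prop}

\begin{proof}
Let $e$ be the generic dimension of the intersection. Put $J=9nD/2+1$ and $L=2n(J+1)$. Consider a brickwork of $L+D+\tau+2$ layers, and let $\widetilde T$ be its space \eqref{eq:tangent}. Place translates $c_1,\dots,c_J$ of $c$, spaced $2n$ layers apart, with heights in $[1,L]$. Let $E_j$ be the corresponding translates of $E$. The gate strings of the first $L$ layers and the $E_j$ together involve $O(n^4)$ strings. For large $C$, then, Lemmas \ref{lem:trans} and \ref{lem:cert} apply below, and the whole brickwork falls under the first case of Theorem \ref{thm:dim}. We estimate the generic dimension $r$ of $\widetilde T+\sum_jE_j$ in two ways.

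Above each $c_j$ lies a translate of the circuit that defines $T[c,\tau+2]$. For generic gates, its span meets $E_j$ in dimension $e$. If $\epsilon^-=1$, then $E_j\cap\widetilde T$ also contains the product of the two output spaces of the translate of $b^-$. This nine-dimensional space meets the span above $c_j$ trivially, because lowering $c_j$ through that gate adds nine dimensions. Thus $\dim(E_j\cap\widetilde T)\ge e+9\epsilon^-$, and
\[
r\le\rho(\tau+2)+\tfrac{9n}{2}(L+D)+J(\dim E-e-9\epsilon^-).
\]

Now specialize. Choose the first $L$ layers by Lemma \ref{lem:cert}, and let $W$ be the span of their gate strings and of all the $E_j$. Choose the last $\tau+2$ layers generically and the middle $D$ layers by Lemma \ref{lem:trans}. This gives
\[
r\ge\rho(\tau+2)+\dim W\ge\rho(\tau+2)+\tfrac{9n}{2}L+J(\dim E-\kappa).
\]
Comparing the two estimates, we get $J(e+9\epsilon^--\kappa)\le9nD/2<J$. Since these are integers, $e\le\kappa-9\epsilon^-$. The right side is $9\epsilon^+$ for adjacent cells and $6$ for nonadjacent cells. When $\epsilon^+=1$ the intersection contains $\fn_{b^+}$, so the two are equal.
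\end{proof}

\begin{thm}\label{thm:main}
There is a constant $C$ such that a brickwork circuit of $R\le4^n/9-Cn^8$ independent Haar-random gates is almost surely identifiable. In particular, the complexity of its product is almost surely exactly $R$.
\end{thm}

\begin{proof}
Let $\tau$ be the depth, and sample two extra layers for use in the argument. Almost surely no gate is free, and the conclusions of Propositions \ref{prop:crit} and \ref{prop:cells} and the directness statement after Theorem \ref{thm:dim} hold for all cuts $c$ with heights in $[0,\tau]$. Fix such gates. We show by induction on its size that the circuit $A$ between $c$ and height $\tau$ is identifiable. Size zero is immediate.

We will use the following fact. A two-qubit unitary that conjugates one single-qubit space $\fp_x$ onto another is free. Indeed, after composing it with a free gate we may assume that it commutes with $\fp_x$, and it then acts on the other qubit alone.

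Let $A'$ be a circuit of at most the size of $A$ with the same product, written with its free gates at the end. By Proposition \ref{prop:crit} it has the same size as $A$, and $\fn_{b'}\subseteq T[c,\tau]$ for each of its gates $b'$. Call a gate \emph{initial} if both of its inputs are initial wires.

\emph{Every initial gate of $A'$ acts on the same pair as an initial gate of $A$.} Let its pair be $\{x,y\}$, so that $\fp_x\otimes\fp_y\subseteq T[c,\tau]$. If $x$ and $y$ lie in different cells, Proposition \ref{prop:cells} gives $\epsilon^+=1$ and $\fp_x\otimes\fp_y=\fn_{b^+}$. One of the two cells is a pair, and an output space of its gate must equal $\fp_x$ or $\fp_y$. That gate is then free, a contradiction. So $\{x,y\}$ is a cell. Its gate $a$ satisfies $\fn_a\subseteq T[c,\tau]$. Since the sum defining $T[c,\tau+2]$ is direct, $a$ belongs to $A$.

\emph{Some initial gate of $A'$ equals $fg_a$, where $a$ is the initial gate of $A$ on the same pair and $f$ is a free gate on that pair.} Suppose first that all gates of $A'$ are initial. The sizes agree, so the same is true of $A$, with the same pairs. Writing $g'_a$ for the gates of $A'$, we see that $\prod_a g_a(g'_a)^{-1}$ is free. It permutes the single-qubit spaces and preserves each pair, so each of its factors is free.

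Otherwise, let $b'$ be the first gate of $A'$ that is not initial. One input of $b'$ is an output of an initial gate $a'$, which acts on a cell $Q_1$. The other input is an initial wire or an output of an initial gate. It is not the second output of $a'$, since merging $a'$ and $b'$ would give a smaller circuit, contrary to Proposition \ref{prop:crit}. Its space is therefore supported on a cell $Q_2\ne Q_1$. So $\fn_{b'}$ is a nine-dimensional subspace of $E(Q_1,Q_2)\cap T[c,\tau]$, and Proposition \ref{prop:cells} gives $\fn_{b'}=\fn_{b^+}$. Comparing the tensor factors on $Q_1$, we see that $a'$ shares an output space with the gate $a$ of $A$ on $Q_1$. Thus $g'_{a'}g_a^{-1}$ conjugates one single-qubit space onto another, and is free.

In both cases $A'$ is equivalent to $g_a$ followed by a circuit $A''$ with one gate fewer. The product of $A''$ equals that of the circuit obtained from $A$ by raising $c$ through $a$. These two circuits are equivalent by induction, and hence so are $A'$ and $A$.
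\end{proof}

\begin{rmk}
The range is sharp up to the additive polynomial. If $R-n/2\ge4^n/9+C_0n^7$, then by Theorem \ref{thm:dim} the products of $\tau-1$ layers contain a nonempty open set. A random circuit of $\tau$ layers has its product in this set with positive probability, and it is then not optimal.
\end{rmk}

\section{Optimality for CNOT Circuits}\label{sec:cnot}

Circuits are also measured by their number of CNOT gates. Shende, Markov and Bullock \cite{SMB} showed by counting parameters that almost every unitary needs at least $(4^n-3n-1)/4$ of them. General constructions such as \cite{KA} use about $\frac{22}{48}4^n$, while the computations in \cite{WKK} suggest that the lower bound is attained. The same certificate shows that it is attained on an open set, up to an additive polynomial.

\begin{thm}\label{thm:cnot}
There is a constant $C$ with the following property. Consider the brickwork of $R$ gates, all equal to $\SW\cdot\CZ$, with an arbitrary single-qubit unitary on every wire.
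\begin{enumerate}
\item If $R\le4^n/4-Cn^9$ and the single-qubit unitaries are Haar-random, then almost surely no circuit of free gates and fewer than $R$ CNOT gates has the same product.
\item If $R\ge4^n/4+Cn^9$, then the products contain a nonempty open set.
\end{enumerate}
Consequently, all unitaries in some nonempty open subset of $PU(d)$ can be implemented with single-qubit gates and $4^n/4+O(n^9)$ CNOT gates.
\end{thm}

\begin{proof}
The tangent space is now the sum of the wire spaces. Since $\CZ$ commutes with $Z$ on either qubit, each gate adds at most four dimensions. Any architecture of free gates and $R'$ CNOT gates thus has dimension at most $3n+4R'$. For our brickwork the increment per layer is at most $2n$, and it is nonincreasing as before.

Exchange gates belong to this family. By (E), four gate strings of each exchange gate occupy a single output, and so lie in wire spaces. Lemma \ref{lem:cert} therefore gives $2nL$ distinct strings in the span of $L$ layers.

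We next show that $3n$ layers of this family can implement an arbitrary brickwork layer. In $n$ consecutive layers, every rightward line crosses every leftward line twice, and all lines return to their starting sites. With trivial single-qubit unitaries the product is therefore the identity. Inserting rotations $e^{i\theta X}$ just after the first layer produces independent rotations generated by $X\otimes Z$ on the pairs of that layer. Inserting them just before the last layer does the same on the pairs of the other parity. Every two-qubit unitary is a product of three such rotations and single-qubit gates \cite{KC}, which proves the claim. Hence the family exhausts $PU(d)$, and Lemma \ref{lem:trans} holds for it with $D'=3nD$ layers.

Now repeat the proof of Theorem \ref{thm:dim} with $2n$ in place of $9n/2$, and with $L=2nD'$, $m=2nL$ and $K=32m^2=O(n^8)$. It shows that the dimension is $3n+4R$ in the range of (1) and $N$ in the range of (2). Both assertions follow. For the last statement, move all SWAP gates to the end of the circuit, where the resulting permutation costs at most $3n$ CNOT gates.
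\end{proof}

These arguments have limits. Theorem \ref{thm:cnot} concerns an open set and gives no upper bound for every unitary. Ranks of Jacobians also give no quantitative lower bound on the cost of approximating a unitary. Finally, Lemma \ref{lem:trans} needs polynomial codimension, so Theorem \ref{thm:dim} leaves a window of polynomial width undecided. We expect that nothing exceptional happens there.

\begin{conj}
For all sufficiently large even $n$ and all $\tau$, the matroid $\mm(B_\tau)$ has rank $\min(3n+9n\tau/2,\ 4^n-1)$.
\end{conj}

\end{document}
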